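# The p-cells of a Weyl group are its Kazhdan–Lusztig cells exactly when p is good

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a finite Weyl group and a good prime $p$, the left, right and two-sided cells of the $p$-canonical basis are the Kazhdan–Lusztig cells. The cell modules and the two-sided cell order are also unchanged. For every bad prime the two-sided cells do change. We also prove, for all primes, the formula conjectured by Elias and Jensen for the action of the half twist on $p$-cells.

## 1. Introduction

Let $W$ be the Weyl group of a finite root system and $\mathcal H$ its Hecke algebra over $\mathbb Z[v^{\pm1}]$. We use the conventions of [J1]. The Kazhdan–Lusztig (KL) basis $b_w$ and the $p$-canonical basis ${}^pb_w$ of [JW] are related by
$${}^pb_w=\sum_y m_{y,w}\,b_y ,\qquad m_{y,w}\in\mathbb Z_{\ge0}[v^{\pm1}].$$
The matrix $(m_{y,w})$ is unitriangular for the Bruhat order, and both bases have nonnegative structure constants. We write $\le$ and $\le_p$ for their **two-sided cell preorders**, in which $w_0$ is minimal.

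The bad primes are $2$ in types $B,C,D$; $2,3$ in types $G_2,F_4,E_6,E_7$; and $2,3,5$ in type $E_8$. All other primes are good.

**Previous results.** Jensen [J1] introduced $p$-cells and proved that they equal the KL cells in type $A$. He showed that KL left cells are unions of left $p$-cells in type $E_6$, and in types $B$, $C$, $F_4$ for $p>2$. He found that this fails for $p=2$ in type $C_3$. He proposed that it should hold for all good primes, and asked about type $D$ in particular. In [J2] he introduced $p$-families and applied Perron–Frobenius theory to them. Miemietz, Roth and Tubbenhauer [MRT] recently determined the $p$-cells arising from two particular KL cells, the subregular and submaximal ones, in all classical types, with computations in exceptional types.

**Theorem A.** *Suppose $p$ is good.*

1. *The left, right and two-sided $p$-cells of $W$ are the left, right and two-sided KL cells.*
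2. *Each left $p$-cell module is isomorphic, over $\mathbb Z[v^{\pm1}]$, to the corresponding KL cell module.*
3. *The preorders $\le_p$ and $\le$ coincide, and $m_{y,w}\neq0$ implies $y\le w$.*

*Conversely, if $p$ is bad, the partitions of $W$ into two-sided $p$-cells and two-sided KL cells differ.*

This proves Jensen's prediction with equality in place of refinement. The two bases themselves differ for arbitrarily large primes as the rank grows [W], even within a single cell [LM]. We make no claim about the one-sided preorders.

**Theorem B.** *Let $p$ be any prime and $J$ a two-sided $p$-cell. There are integers $n,x$ and an involution $w\mapsto w^\sharp$ of $J$, preserving left $p$-cells, such that for all $w\in J$*
$$H_{w_0}\,{}^pb_w\equiv(-1)^n v^{x}\,{}^pb_{w^\sharp}\quad\text{modulo lower $p$-cells.}$$
*More precisely, let $F$ be the Rouquier complex of $w_0$ and $B_w$ the indecomposable object of the Hecke category with class ${}^pb_w$. The minimal complex of $FB_w$ has exactly one summand not in a lower cell, namely $B_{w^\sharp}(x)$ in degree $n$.*

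Elias and Jensen [EJ] conjectured this formula and verified it in rank at most $6$. They also predict that $n$ increases strictly with $J$, which we do not prove.

**Method.** In characteristic zero, a categorified cell module is obtained by equivariantization from a category with an action of Lusztig's finite group $G$. We construct a $G$-stable integral model of that category whose special fibre has no nilpotent stable ideals. When $p\nmid|G|$, each $g\in G$ fixes at most as many indecomposables in the special fibre as in the generic fibre. The numbers of orbits agree, so Burnside's lemma forces equality. This prevents Lusztig families from splitting.

Both bases are compatible with direct products, so we assume that $W$ is irreducible.

## 2. Positivity

We specialize $v=1$ unless stated otherwise. By positivity this does not change the preorders. Put $\theta=\sum_{w\in W}{}^pb_w$.

For a two-sided $p$-cell $J$, let $I_{\le J}\supset I_{<J}$ be the corresponding ideals of $\mathbb QW$. Let $\mathcal F_J\subset\operatorname{Irr}W$ be the set of constituents of $I_{\le J}/I_{<J}$. Since $\mathbb QW$ is split semisimple, these sets partition $\operatorname{Irr}W$. A two-sided KL cell $\mathbf c$ similarly gives a Lusztig family $\mathcal F_{\mathbf c}$. We write $[\Gamma]$ for the module of a left cell $\Gamma$.

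The object $B_x$ has left and right dual $B_{x^{-1}}$, so
$$B_x\text{ is a summand of }B_xB_{x^{-1}}B_x.\tag{2.1}$$
In particular $J^{-1}=J$. The next two lemmas are Perron–Frobenius arguments of the kind used in [KM, J2].

**Lemma 2.1.** *There are $\lambda>0$ and $\epsilon=\sum_{x\in J}\epsilon_x\,{}^pb_x$, with all $\epsilon_x$ real and positive, such that $\theta\epsilon\equiv\epsilon\theta\equiv\lambda\epsilon$ modulo $\mathbb RI_{<J}$. The class of $\epsilon$ lies in a single simple factor of $\mathbb RI_{\le J}/\mathbb RI_{<J}$, corresponding to some $E_J\in\mathcal F_J$.*

*Proof.* The operator $h\mapsto\theta h\theta$ on the quotient has a strictly positive matrix. Let $\epsilon$ span its Perron–Frobenius line. This line is preserved by left and right multiplication by $\theta$, by central idempotents, and by the anti-involution $w\mapsto w^{-1}$. The last of these shows that the left and right eigenvalues agree. ∎

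**Lemma 2.2.** *Let $V$ be an $\mathbb RW$-module with a finite basis in which every ${}^pb_w$ acts by a nonnegative matrix. Suppose $I_{<J}V=0$ and the matrix of $\sum_{x\in J}{}^pb_x$ has no zero row or column. Then the matrix of $\theta$ is block diagonal with strictly positive blocks, each with Perron–Frobenius eigenvalue $\lambda$.*

*Proof.* The row and column sums of $\epsilon$ give strictly positive right and left $\lambda$-eigenvectors $u,u'$ of $\theta$. The numbers $u'_i\theta_{ij}u_j$ form a flow with equal inflow and outflow at each vertex. Thus every edge with $\theta_{ij}>0$ lies on a directed cycle. The relation $\theta_{ij}>0$ is reflexive. It is transitive because $\theta^2\le N\theta$ coefficientwise for some $N$. So it is an equivalence relation. ∎

**Lemma 2.3.** *For each two-sided KL cell $\mathbf c$ there is a two-sided $p$-cell $J(\mathbf c)$ such that, for any KL left cell $\Gamma\subset\mathbf c$,*
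$$w\ge_pJ(\mathbf c)\iff{}^pb_w[\Gamma]\ne0\iff m_{y,w}\neq0\text{ for some }y\ge\mathbf c.\tag{2.2}$$
*We have $E_{J(\mathbf c)}\in\mathcal F_{\mathbf c}$. The map $\mathbf c\mapsto J(\mathbf c)$ is injective and order preserving.*

*Proof.* The element $b_y$ acts nontrivially on $[\Gamma]$ exactly when $y\ge\mathbf c$. Positivity gives the second equivalence. It also shows that $U=\{w:{}^pb_w[\Gamma]\neq0\}$ is an upper set for $\le_p$.

The matrix of $\theta$ on $[\Gamma]$ is strictly positive. So for $w,w'\in U$, the product ${}^pb_w\,\theta\,{}^pb_{w'}$ acts nontrivially, and $w,w'$ have a common lower bound in $U$. Thus $U$ has a least cell $J(\mathbf c)$. By (2.2), the map is order preserving.

Finally, the element $\epsilon$ attached to $J(\mathbf c)$ acts nontrivially on $[\Gamma]$, while $I_{<J(\mathbf c)}$ acts by zero. Hence $E_{J(\mathbf c)}\in\mathcal F_{\mathbf c}$, which gives injectivity. ∎

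**Lemma 2.4.** *The following are equivalent:*

* (a) $\mathcal F_{\mathbf c}\subset\mathcal F_{J(\mathbf c)}$ *for all* $\mathbf c$.
* (b) *The two-sided $p$-cells are the two-sided KL cells.*

*When they hold, $J(\mathbf c)=\mathbf c$, and each of $y\le w$ and $m_{y,w}\ne0$ implies $y\le_pw$.*

*Proof.* Assume (a). Both kinds of families partition $\operatorname{Irr}W$, so the injection $J(\cdot)$ is bijective and $\mathcal F_{\mathbf c}=\mathcal F_{J(\mathbf c)}$. Let $\Omega\subset W$ be a lower set for $\le_p$. Let $\Omega'$ be the union of those $\mathbf c$ with $J(\mathbf c)\subset\Omega$; it is a lower set for $\le$. The ideals spanned by $\{{}^pb_w\}_{w\in\Omega}$ and $\{b_w\}_{w\in\Omega'}$ have the same constituents, so they are equal. Unitriangularity gives $\Omega=\Omega'$. Taking differences of lower sets gives $J(\mathbf c)=\mathbf c$.

Assume (b). Then $J(\cdot)$ is a permutation of a finite poset, and $J(\mathbf c)\le_p\mathbf c$ by (2.2). So it is the identity, and the last assertion follows from Lemma 2.3. Consequently the two bases span the same ideal on every lower set for $\le_p$. This gives (a). ∎

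## 3. Module categories

Let $\mathbb K$ be an algebraically closed, spherically complete extension of $\mathbb Q_p$ with $|\mathbb K^\times|=\mathbb R_{>0}$. We take the field $\Omega_p$ of [R, Ch. 3, §2], which is abstractly isomorphic to $\mathbb C$. Let $\mathbb O$ be its valuation ring, $\mathfrak m$ the maximal ideal, and $k$ the algebraically closed residue field. We use three standard facts:

* Finitely generated torsion-free $\mathbb O$-modules are free.
* Idempotents lift modulo $\mathfrak m$ in finite $\mathbb O$-algebras, since $\mathbb O$ is henselian.
* Every ultrametric norm on a finite-dimensional $\mathbb K$-space has an orthonormal basis [BGR, §2.4.4]. Thus norms correspond bijectively to finitely generated spanning $\mathbb O$-submodules, their unit balls.

Let $\mathcal C^{\rm gr}$ be the Hecke category over $\mathbb Z_p$, for a Cartan realization satisfying Demazure surjectivity [EW, JW]. Its indecomposables $B_w$ have classes ${}^pb_w$. Their degree-zero endomorphism rings are local with residue field $\mathbb F_p$.

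Let $\mathcal S$ be the ungraded category of Soergel bimodules over the coinvariant algebra over $\mathbb K$. Its indecomposables $S_w$ have classes $b_w$. There is a monoidal functor $\mathcal C^{\rm gr}\to\mathcal S$.

Define $\mathcal C$ to have the objects of $\mathcal C^{\rm gr}$, with morphisms the $\mathbb O$-span in $\mathcal S$ of the images of morphisms of all degrees. These Hom spaces are free of finite rank. The ring $\operatorname{End}_{\mathcal C}(B_w)$ is local, since it is finite and graded with local degree-zero part. So $\mathcal C$ and $k\otimes\mathcal C$ are Krull–Schmidt monoidal categories with duals, with indecomposables $B_w$ and split Grothendieck ring $\mathbb ZW$. Put
$$T=\bigoplus_{w\in W}B_w,\qquad\Theta=\bigoplus_{x\in J}B_x\cong\Theta^*.$$

A *representation* over $\mathbb O$, $k$ or $\mathbb K$ is a category $\mathcal M=A\text{-proj}$, with $A$ free of finite rank over that ring, together with a linear action of $\mathcal C$. The action extends to $A$-modules. It is exact because objects of $\mathcal C$ have duals.

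For a representation over a field, put
$$\operatorname{Nil}(\mathcal M)=\{f: Tf\text{ lies in the radical of }\mathcal M\}.$$
This is the largest $\mathcal C$-stable ideal in the radical, and it is nilpotent. Call $\mathcal M$ *reduced* if this ideal is zero.

Say that $\mathcal M$ has *type $J$* if $B_w$ acts by zero for $w<_pJ$ and $\Theta$ kills no nonzero $A$-module. By adjunction, the second condition holds if every object of $\mathcal M$ is a summand of some $\Theta Q$.

The next lemma is a version of the projectivity theorem of [KMMZ].

**Lemma 3.1.** *Let $\mathcal M$ be reduced of type $J$ over $k$. For $x\in J$ and any morphism $f$ of $\mathcal M$, the morphism $B_xf$ is isomorphic to $\mathrm{id}\oplus0$. Hence $\Theta N$ is projective for every finite-dimensional module $N$.*

*Proof.* Let $\#P$ denote the number of indecomposable summands of $P$, and put $d(P)=\sum_{x\in J}\epsilon_x\,\#(B_xP)$. Then $d(P)>0$ for $P\ne0$, and $d(TP)=\lambda d(P)$.

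Every morphism $f$ is isomorphic to $\mathrm{id}_Q\oplus f'$ with $f'$ radical, and $Q$ is unique up to isomorphism. Put $r(f)=d(Q)$. Then
$$r(Tf)=\lambda r(f)+r(Tf')\ge\lambda r(f).$$
Equality holds exactly when $f'\in\operatorname{Nil}(\mathcal M)$, that is, when $f'=0$. The function $X\mapsto r(Xf)$ is additive, so Lemma 2.1 gives
$$\sum_x\epsilon_x\,r(TB_xf)=\lambda\sum_x\epsilon_x\,r(B_xf).$$
Thus equality holds for each morphism $B_xf$. For the last assertion, apply this to a projective presentation of $N$. ∎

Let $\mathcal P$ be the quotient of $k\otimes\operatorname{add}\{B_w:w\le_pJ\}$ by the morphisms factoring through lower cells. Let $\bar{\mathcal P}=\mathcal P/\operatorname{Nil}(\mathcal P)$. It is reduced, it has type $J$ by (2.1), and $K_0(\bar{\mathcal P})_{\mathbb Q}=I_{\le J}/I_{<J}$.

**Proposition 3.2.** *Let $\mathcal M=A\text{-proj}$ have type $J$ over $k$.*

1. *All constituents of $K_0(\mathcal M)_{\mathbb Q}$ lie in $\mathcal F_J$.*
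2. *If $\Theta N$ is projective for all finite-dimensional $N$, then the Cartan matrix of $A$ is nonsingular.*

*Proof.* Let $G_0$ denote the rational Grothendieck group of finite-dimensional modules. By adjunction it is the contragredient of $(K_0)_{\mathbb Q}$, so the two have the same constituents. Fix a simple $A$-module $L$ and consider
$$\Psi:\mathcal P\to A\text{-mod},\qquad X\mapsto XL.$$

*Step 1: $\Psi$ kills $\operatorname{Nil}(\mathcal P)$.* Let $f:X\to Y$ represent an element of this ideal, and suppose $\Psi f\neq0$. Put $Z=Y^*X$ and $\varphi=\mathrm{ev}\circ Y^*f:Z\to\mathbf 1$. The map $\varphi_L:ZL\to L$ is adjoint to $\Psi f$. It is therefore nonzero, hence surjective. So for every $n$ the composite
$$\Theta Z^nL\to\Theta Z^{n-1}L\to\dots\to\Theta L\neq0$$
is surjective. But each $\Theta Z^i\varphi$ lies in the nilpotent ideal $\operatorname{Nil}(\mathcal P)$. This is a contradiction.

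Thus $\Psi$ extends to a right exact functor $\bar\Psi$ on modules over $\bar{\mathcal P}$, commuting with $\mathcal C$.

*Step 2: $\bar\Psi$ is exact.* We argue as for exact module categories [EO]. If $\xi$ is a short exact sequence, then $\Theta\xi$ splits by Lemma 3.1. So $\Theta\bar\Psi\xi\cong\bar\Psi\Theta\xi$ is exact. Since $\Theta$ is exact and kills no nonzero $A$-module, $\bar\Psi\xi$ is exact.

*Step 3: $L$ is in the image.* Put $U=\Theta^*\Theta$. The bar sequence
$$UUL\xrightarrow{\ \mathrm{ev}\,U-U\,\mathrm{ev}\ }UL\to L\to0$$
splits after applying $\Theta$, so it is exact. Thus $L=\bar\Psi(\operatorname{coker}(UU\to U))$.

So every simple class lies in the image of a $W$-linear map from $G_0(\bar{\mathcal P})$. This proves (1). It follows that $G_0(A)=I_{\le J}G_0(A)$. Under the hypothesis of (2), the right side is spanned by projective classes. This proves (2). ∎

The same proofs apply in characteristic zero, with $\mathcal S$ in place of $k\otimes\mathcal C$ and a KL cell in place of $J$.

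## 4. Integral models

For a representation $\mathcal M=A\text{-proj}$ over $\mathbb O$, put $\mathcal M_k=(k\otimes A)\text{-proj}$ and $\mathcal M_{\mathbb K}=(\mathbb K\otimes A)\text{-proj}$. Lifting idempotents gives a $W$-linear map
$$\iota:K_0(\mathcal M_k)=K_0(\mathcal M)\longrightarrow K_0(\mathcal M_{\mathbb K}).$$
It preserves the form $\dim\operatorname{Hom}$. So $\iota$ is injective whenever the Cartan matrix of $\mathcal M_k$ is nonsingular.

The following is an analogue of the reduced fibre theorem of rigid geometry.

**Proposition 4.1.** *Let $\mathcal V$ be a reduced representation over $\mathbb K$, with a commuting action of a finite group $G$. Suppose that:*

* *every nonzero object generates $\mathcal V$ under $\mathcal C$, $G$, direct sums and summands;*
* *$B_w$ acts by zero for $w<_pJ$, and $\Theta$ acts nontrivially.*

*Then there is a representation $\mathcal M$ over $\mathbb O$, with a commuting $G$-action, such that $\mathcal M_{\mathbb K}\simeq\mathcal V$ equivariantly and $\mathcal M_k$ is reduced of type $J$.*

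*Proof.* Let $\mathcal D$ be the monoidal category of $G$-graded objects of $\mathcal C$. It acts on $\mathcal V$, and we may assume the action is strict. Every object of $\mathcal D$ is a summand of a sum of copies of $D_0=\bigoplus_{g\in G}Tg$.

Fix an additive generator $P$ of $\mathcal V$ and put $\mathcal E(D,D')=\operatorname{Hom}(DP,D'P)$. Call a family of finitely generated spanning $\mathbb O$-submodules $\Lambda(D,D')\subset\mathcal E(D,D')$ an *order* if it contains the morphisms coming from $\mathcal D$ and is closed under composition and under $f\mapsto Df$. In terms of the associated norms, these conditions read
$$\|u\|\le1\ \ (u\text{ from }\mathcal D),\qquad\|f\circ f'\|\le\|f\|\,\|f'\|,\qquad\|Df\|\le\|f\|.\tag{4.1}$$
All the families below are closed under composition with morphisms of $\mathcal D$. Inclusions between them can therefore be checked on $(D_0,D_0)$.

*Step 1: an order exists.* Choose a basis $f_i$ of $\mathcal E(D_0,D_0)$. Let $I$ be the $\mathbb O$-span of the morphisms $u\circ D_0f_i\circ u'$, with $u,u'$ from $\mathcal D$. Each $I(D,D')$ is finitely generated and spans $\mathcal E(D,D')$. The family is $\mathcal D$-stable because $D_0$ is an additive generator. Choose $0\neq\pi\in\mathbb O$ with $I\circ I\subset\pi^{-1}I$. Then $\Lambda_0=\operatorname{im}\mathcal D+\pi I$ is an order.

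*Step 2: a maximal order exists.* Take a chain of orders containing $\Lambda_0$. The infimum of their norms is an ultrametric seminorm satisfying (4.1). We show that it is a norm.

Let $f\neq0$. Since $\mathcal V$ is reduced, $Tf$ is not radical. So $h\circ Tf$ is a nonzero idempotent for some $h$. Every norm in the chain then satisfies
$$1\le\|h\circ Tf\|\le\|h\|_{\Lambda_0}\,\|f\|.$$
The infimum is therefore a norm, and its unit balls form an order by our choice of $\mathbb K$. Zorn's lemma gives a maximal order $\Lambda$. Its idempotent completion $\mathcal M'$ is a $G$-stable representation over $\mathbb O$ with generic fibre $\mathcal V$.

*Step 3: $\mathcal M'_k$ is reduced.* The ideal $\operatorname{Nil}(\mathcal M'_k)$ is $G$-stable. If it is nonzero, its last nonzero power is a $\mathcal D$-stable ideal of square zero. Lift a nonzero element of that power to $f\in\Lambda(D_0,D_0)$.

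Let $I$ now be the span of the morphisms $a\circ D_0f\circ a'$ with $a,a'\in\Lambda$. This is a $\mathcal D$-stable ideal of $\Lambda$ containing $f$. Its Hom spaces are finitely generated, and $I\circ I\subset\mathfrak m\Lambda$. By finite generation and divisibility of the value group, $I\circ I\subset\pi^2\Lambda$ for some $0\ne\pi\in\mathfrak m$. Then $\Lambda+\pi^{-1}I$ is a strictly larger order, a contradiction.

*Step 4.* Let $\mathcal M\subset\mathcal M'$ be the full subcategory of summands of objects $\Theta Q$. It is $\mathcal D$-stable. Its generic fibre is nonzero, so it is all of $\mathcal V$. Its special fibre is a full stable subcategory of $\mathcal M'_k$, so it is reduced. It has type $J$ because $\Theta$ is a summand of $\Theta\Theta\Theta$. ∎

For $H\subset G$, let $\mathcal M\rtimes H$ be the category of summands of the induced equivariant objects $\operatorname{Ind}P=\bigoplus_{h\in H}hP$. It is a representation, its modules are the $H$-equivariant modules, and its formation commutes with base change. If $|H|$ is invertible, it consists of all $H$-equivariant objects of $\mathcal M$.

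## 5. Input from characteristic zero

Let $\Gamma\subset\mathbf c$ be a KL left cell with distinguished involution $d$. We use three published results.

**(K1)** [L2, Chs. 18–21]. Let $\mathbb J$ be the asymptotic ring, with basis $t_w$. There is a homomorphism $\mathcal H\to\mathbb J[v^{\pm1}]$ that becomes an isomorphism over $\mathbb Q(v)$, and also over $\mathbb Q$ at $v=1$. Through it, $b_y\mapsto t_y$ identifies $[\Gamma]$ with $\mathbb Jt_d[v^{\pm1}]$. Hence endomorphisms of $[\Gamma]$ are right multiplications by elements of $t_d\mathbb Jt_d[v^{\pm1}]$, and likewise over $\mathbb Q$ at $v=1$. There is a trace $\tau:\mathbb J\to\mathbb Z$ with $\tau(t_d)=1$ that is a combination of all irreducible characters with positive rational coefficients.

**(K2)** [BFO], proving [L1, Conjecture 3.15]. Exclude the three *exceptional* cells, whose families consist of two characters of degree $512$ in $E_7$ or $4096$ in $E_8$. Then the truncated convolution category of $\mathbf c$ is $\operatorname{Coh}_G(X\times X)$. Here $G$ is Lusztig's group of the family, and $X=\bigsqcup_\Gamma G/H_\Gamma$ with the subgroups $H_\Gamma$ of [L1, §3]. In particular, the fusion category categorifying $t_d\mathbb Jt_d$ is
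$$\mathcal A_\Gamma\simeq\operatorname{Coh}_G(G/H_\Gamma\times G/H_\Gamma).$$
Only bad primes divide $|G|$.

**(K3)** [MMMTZ, ungraded version, combined with $\mathcal H$-reduction as recalled there in §1]. Let $\mathcal N$ be the cell 2-representation of $\mathcal S$ attached to $\Gamma$. It categorifies $[\Gamma]$ and has no nonzero proper stable ideal. Its category of $\mathcal S$-module endofunctors is $\mathcal A_\Gamma^{\rm op}$. The simple object indexed by $x\in\Gamma\cap\Gamma^{-1}$ sends $S_d$ to $S_x$.

By (K1), this simple object acts on $[\Gamma]$ as right multiplication by $t_x$. So $K_0(\mathcal A_\Gamma)_{\mathbb Q}^{\rm op}=\operatorname{End}_W([\Gamma]_{\mathbb Q})$.

**Lemma 5.1.** *Let $\mathbf c$ be non-exceptional, $J=J(\mathbf c)$ and $H=H_\Gamma$. There is an $\mathcal S$-module category $\mathcal V$ with a commuting $G$-action that satisfies the hypotheses of Proposition 4.1 and has the following properties:*

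* $\mathcal V\rtimes H\simeq\mathcal N$;
* *the $W$-module $K_0(\mathcal V)_{\mathbb Q}^G$ is irreducible.*

*Proof.* The category $\mathcal A_\Gamma$ is that of $\mathbb K[H]$-bimodules in $\operatorname{Vec}_G$, so it is Morita equivalent to $\operatorname{Vec}_G$. Transport $\mathcal N$ through this Morita equivalence [ENO, §4]. This amounts to taking modules in $\mathcal N$ over a separable algebra of $\mathcal A_\Gamma$, so it commutes with the $\mathcal S$-action. We obtain $\mathcal V$ with $\mathcal V\rtimes H\simeq\mathcal N$, where bimodules act by $\otimes_{\mathbb K[H]}$.

We have $\mathcal S$-linear functors $\operatorname{Ind}:\mathcal V\to\mathcal N$ and $\operatorname{Res}:\mathcal N\to\mathcal V$, with $\operatorname{Res}\operatorname{Ind}=\bigoplus_{h\in H}h$. The generation hypothesis therefore passes from $\mathcal N$ to $\mathcal V$. The hypothesis on $J$ follows from (2.2).

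The preimage of $\operatorname{Nil}(\mathcal V)$ under $\operatorname{Res}$ is a proper stable ideal of $\mathcal N$, so it is zero. It contains $\operatorname{Ind}f$ for every $f\in\operatorname{Nil}(\mathcal V)$. Thus $\mathcal V$ is reduced.

The bimodule $\rho=\mathbb K[H]\otimes\mathbb K[G]\otimes\mathbb K[H]$ acts on $\mathcal N$ as $\operatorname{Ind}\circ(\bigoplus_gg)\circ\operatorname{Res}$. Its product with any bimodule, on either side, is a multiple of $\rho$. So it spans a one-dimensional two-sided ideal of $\operatorname{End}_W([\Gamma]_{\mathbb Q})$, and its image in $[\Gamma]_{\mathbb Q}$ is irreducible. The formula for $\operatorname{Res}\operatorname{Ind}$ shows that $\operatorname{Ind}$ identifies $K_0(\mathcal V)^G_{\mathbb Q}$ with this image. ∎

## 6. Two-sided cells at good primes

**Proposition 6.1.** *If $\mathbf c$ is exceptional, or if $p\nmid|G|$, then $\mathcal F_{\mathbf c}\subset\mathcal F_{J(\mathbf c)}$.*

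*Proof.* Put $J=J(\mathbf c)$. Suppose first that $\mathbf c$ is exceptional. The automorphism $v\mapsto-v$, $H_w\mapsto(-1)^{\ell(w)}H_w$ of $\mathcal H$ interchanges the two characters of the family [GP, §9.2]. By parity it sends each ${}^pb_w$ to $\pm{}^pb_w$, so it preserves all $p$-cell ideals. Both characters therefore lie in one $p$-family. One of them is $E_J$, so this family is $\mathcal F_J$.

Now let $\mathbf c$ be non-exceptional with $p\nmid|G|$. Fix a left cell $\Gamma\subset\mathbf c$. Take $\mathcal V$ from Lemma 5.1 and its model $\mathcal M$ from Proposition 4.1. Let $Y$ and $Y'$ be the $G$-sets of isomorphism classes of indecomposables in $\mathcal V$ and $\mathcal M_k$.

*Step 1: $|Y'^g|\le|Y^g|$ for all $g\in G$.* Put $C=\langle g\rangle$. The representation $\mathcal M_k\rtimes C$ has type $J$. For an equivariant module $N$, the module $\Theta N$ is projective by Lemma 3.1. By Maschke's theorem it is projective as an equivariant module. Proposition 3.2 now shows that
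$$\iota_C:K_0(\mathcal M_k\rtimes C)_{\mathbb Q}\longrightarrow K_0(\mathcal V\rtimes C)_{\mathbb Q}$$
is injective, and that all constituents of its source lie in $\mathcal F_J$.

The character group $\widehat C=\operatorname{Hom}(C,\mathbb O^\times)$ acts on both sides by twisting, and $\iota_C$ is equivariant. We apply Clifford theory, noting that cyclic groups have trivial Schur multiplier. The indecomposables of $\mathcal V\rtimes C$ over a $C$-orbit of $Y$ with stabilizer $C_y$ form a $\widehat C$-set isomorphic to $\widehat{C_y}$. This set is free exactly when $C_y=C$.

So a faithful character of $\widehat C$ has multiplicity $|Y^g|$ in the complexified target. Likewise it has multiplicity $|Y'^g|$ in the source. Injectivity gives the inequality.

*Step 2: $|Y'/G|=|Y/G|$.* The map $\iota$ embeds the nonzero $W$-module $K_0(\mathcal M_k)^G_{\mathbb Q}$ in the irreducible module $K_0(\mathcal V)^G_{\mathbb Q}$. Their dimensions, which are the numbers of orbits, therefore agree.

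*Step 3.* Burnside's lemma gives
$$\sum_{g\in G}|Y'^g|=|G|\,|Y'/G|=|G|\,|Y/G|=\sum_{g\in G}|Y^g|.$$
So every inequality in Step 1 is an equality. Hence $Y'\cong Y$ as $C$-sets for every cyclic subgroup $C$. The source and target of $\iota_C$ then have equal dimension. Thus all constituents of $K_0(\mathcal V\rtimes C)_{\mathbb Q}$ lie in $\mathcal F_J$.

*Step 4.* On $\mathcal V\rtimes H$, the functor $\operatorname{Ind}_C^H\operatorname{Res}_C^H$ is tensoring with $\mathbb K[H/C]$. By Artin's induction theorem, the trivial character of $H$ is a rational combination of these permutation characters with $C$ cyclic. So $[\Gamma]_{\mathbb Q}=K_0(\mathcal V\rtimes H)_{\mathbb Q}$ is a quotient of $\bigoplus_CK_0(\mathcal V\rtimes C)_{\mathbb Q}$, and its constituents lie in $\mathcal F_J$. Every member of $\mathcal F_{\mathbf c}$ occurs in some $[\Gamma]$. ∎

By Lemma 2.4, the two-sided $p$-cells are the two-sided KL cells when $p$ is good.

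## 7. Left cells and cell modules

Let $p$ be good. In this section we work over $\mathbb Z[v^{\pm1}]$ unless stated otherwise.

We first recall why a KL left cell module is indecomposable. By (K1), a decomposition would give an idempotent $e\neq0,t_d$ in $t_d\mathbb Jt_d[v^{\pm1}]$. Then $\tau(e)$ and $\tau(t_d-e)$ would be positive rational numbers lying in $\mathbb Z[v^{\pm1}]$ with sum $1$. This is impossible.

By Lemma 2.4, the two-sided cell module $\mathcal H_{\mathbf c}$ has the two bases $(b_x)_{x\in\mathbf c}$ and $({}^pb_x)_{x\in\mathbf c}$. By (2.1), Lemma 2.2 applies to both at $v=1$. It gives decompositions of left $\mathcal H$-modules
$$\mathcal H_{\mathbf c}=\bigoplus_i[\Gamma_i]=\bigoplus_j[\Gamma'_j],$$
where the $\Gamma_i$ are the KL left cells and the $\Gamma'_j$ are the left $p$-cells in $\mathbf c$. Let $\pi_{ij}:[\Gamma'_j]\to[\Gamma_i]$ be the components of the identity. They are $\mathcal H$-linear and have nonnegative matrices.

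At $v=1$, the $\lambda$-eigenspace $U$ of $\theta$ has two bases $(u_i)$ and $(u'_j)$, consisting of the positive eigenvectors of the summands. In particular, the two decompositions have equally many summands. Write $\pi_{ij}u'_j=a_{ij}u_i$. By positivity, $a_{ij}=0$ exactly when $\pi_{ij}=0$.

Introduce indeterminates $z_{ij}$ and consider $\sum z_{ij}\pi_{ij}$ at $v=1$. Its matrix from the $p$-canonical basis to the KL basis is triangular, and each diagonal entry is one of the $z_{ij}$. So its determinant is a monomial. The operator commutes with $\theta$, so it preserves $U$. Hence $\det(z_{ij}a_{ij})$ divides a monomial.

It follows that exactly one permutation contributes to $\det(z_{ij}a_{ij})$. Renumber so that it is the identity. The nonzero off-diagonal $a_{ij}$ then form no directed cycle. After a further renumbering, $\pi_{ij}=0$ for $i>j$, and so
$$\bigoplus_{j\le r}[\Gamma'_j]\ \subset\ \bigoplus_{i\le r}[\Gamma_i]\qquad\text{for all }r.$$

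We prove equality by induction on $r$. Modulo the common submodule for $r-1$, the module $[\Gamma'_r]$ is a direct summand of the whole quotient and is contained in $[\Gamma_r]$. So it is a direct summand of $[\Gamma_r]$. By indecomposability, $\pi_{rr}$ is an isomorphism.

Unitriangularity now gives $\bigcup_{j\le r}\Gamma'_j=\bigcup_{i\le r}\Gamma_i$ for all $r$. Hence $\Gamma'_r=\Gamma_r$. Right cells are obtained by inversion. This proves parts (1) and (2) of Theorem A.

## 8. The two-sided order

Let $p$ be good. By Lemma 2.4, it remains to show that $y\le_pw$ implies $y\le w$. We use characteristic cycles, as in [VW].

Let $\delta_y$ and $\delta^p_y$ be the bases of $(\mathbb ZW)^*$ dual to $b_y$ and ${}^pb_y$. Then
$$\delta_y=\sum_wm_{y,w}(1)\,\delta^p_w.\tag{8.1}$$
Consider the complex flag variety of the Langlands dual group. Define a linear map $\kappa$ by sending $\delta_y$ to the characteristic cycle of the characteristic-zero complex $\mathrm{IC}_{w_0y}$. For any $\delta$, let $Z(\delta)$ be the union of the conjugates of the moment map image of the support of $\kappa(\delta)$. It is a closed subset of the nilpotent cone. We use three known facts.

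* **(G1)** The cycle $\kappa(\delta^p_w)$ is effective. Indeed, for good $p$, the number $m_{y,w}(1)$ is the multiplicity of the modular simple perverse sheaf indexed by $w_0w$ in the reduction of $\mathrm{IC}_{w_0y}$ [AR, §2]. (Indexing conventions are immaterial, since $m$ is invariant under inversion and conjugation by $w_0$ [J1].) By (8.1), $\kappa(\delta^p_w)$ is then the characteristic cycle of that perverse sheaf, which is effective [VW].
* **(G2)** For a closed conjugation-stable set $Z$, the $\delta$ with $Z(\delta)\subset Z$ form a $W\times W$-submodule. This is the equivariance of the characteristic cycle map [KT, T].
* **(G3)** The set $Z(\delta_y)$ is the closure of the special orbit attached to the cell of $y$ [BB]. We have $Z(\delta_w)\subset Z(\delta_y)$ if and only if $y\le w$ [BV; G, Cor. 5.6].

Suppose $y\le_pw$. The functional $h\mapsto\delta^p_y(\theta h\theta)$ is a nonnegative combination of the $\delta^p_z$, and it involves $\delta^p_w$. By (G1) and (G2),
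$$Z(\delta^p_w)\subset Z(\delta^p_y).\tag{8.2}$$
By (G1) and (8.1), $Z(\delta_y)$ is the union of the $Z(\delta^p_z)$ with $m_{y,z}\neq0$. All these $z$ satisfy $y\le_pz$ by Lemma 2.4, and $z=y$ is among them. Hence $Z(\delta_y)=Z(\delta^p_y)$ for every $y$. Now (8.2) and (G3) give $y\le w$. This proves part (3) of Theorem A.

## 9. Bad primes

Let $p$ be bad, and suppose the two-sided $p$-cells are the KL cells. Then $\mathcal F_{\mathbf c}=\mathcal F_{J(\mathbf c)}$ for all $\mathbf c$ by Lemma 2.4.

By the lists in [L1, §3], there is a non-exceptional cell $\mathbf c$ whose set $X$ contains both a fixed point and an orbit $G/H'$ as follows.

| Type | $B,C,D$ | $G_2,E_6,E_7$ | $F_4$ | $E_8$ |
|---|---|---|---|---|
| $G$ | $S_2$ | $S_3$ | $S_4$ | $S_5$ |
| $H'$ | $1$ | $S_2$ | dihedral of order $8$ | $S_4$ |

In each case $p$ divides $|G|$ and $q=[G:H']$ is prime. Choose $\Gamma$ with $H_\Gamma=G$. Define $J,\mathcal V,\mathcal M,Y,Y'$ as in §6. This is possible because Proposition 4.1 has no hypothesis on $p$.

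*Step 1: the $G$-set $Y$.* By Clifford theory, an indecomposable of $\mathcal N=\mathcal V\rtimes G$ restricts to $a$ copies of the sum over one orbit $O\subset Y$. It occurs with multiplicity $a^2|O|$ in its own image under $\operatorname{Ind}\operatorname{Res}$. This functor is tensoring with the regular representation of $G$.

By (K1)–(K3), $K_0(\mathcal N)=K_G(X)$ as a based module over the representation ring. For the trivial line bundles on $G/G$ and $G/H'$, the multiplicities are $1$ and $q$. So $Y$ has a $G$-fixed point and an orbit of size $q$. In each case of the table, some $g\in G$ of order $p$ acts nontrivially on that orbit. Put $C=\langle g\rangle$.

*Step 2: a surjectivity criterion.* Let $D$ be $1$ or $C$. We claim that if $\Theta$ sends all modules of $\mathcal M_k\rtimes D$ to projectives, then
$$\iota_D:K_0(\mathcal M_k\rtimes D)_{\mathbb Q}\to K_0(\mathcal V\rtimes D)_{\mathbb Q}$$
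is surjective.

By the characteristic-zero form of Proposition 3.2, the constituents of the target lie in $\mathcal F_{\mathbf c}=\mathcal F_J$. So the target is spanned by classes $[B_xP]$ with $x\in J$. Choose a stable $\mathbb O$-lattice $P^\circ$ in the module $P$. Then $B_xP^\circ$ is a lattice with projective reduction, so it is projective. This proves the claim.

For $D=1$, the claim together with Lemma 3.1 and Proposition 3.2 shows that $K_0(\mathcal M_k)_{\mathbb Q}\cong K_0(\mathcal V)_{\mathbb Q}$ as $W\times G$-modules. In particular, $g$ moves a point of $Y'$, and $|Y'/C|=|Y/C|$.

Apply Lemma 2.2 to both Grothendieck groups. The blocks of $Y$ are permuted transitively by $G$, and $Y$ has a fixed point, so $Y$ is a single block. Thus $\lambda$ is a simple eigenvalue of $\theta$, and $Y'$ is a single block too.

*Step 3: the criterion holds for $D=C$.* Let $N$ be a $C$-equivariant module over $k$, and let $Q$ be an indecomposable equivariant summand of $\Theta N$. Forgetting equivariance, $Q$ is a nonzero projective. Since $Y'$ is one block, $TQ$ has an indecomposable summand $P$ with $gP\not\cong P$.

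The inclusion and projection of this summand induce equivariant maps
$$\operatorname{Ind}P\to TQ\to\operatorname{Ind}P.$$
The translates of $P$ are pairwise non-isomorphic, so the composite is the identity modulo the radical. Thus $\operatorname{Ind}P$ is an equivariant summand of $TQ$.

Lemma 2.2 applies to the split Grothendieck group of $\operatorname{add}(\Theta N)$, by (2.1) and because $\Theta$ kills no nonzero module. It shows that $Q$ is in turn a summand of $T\operatorname{Ind}P=\operatorname{Ind}TP$. So $Q$ is projective as an equivariant module.

*Step 4.* We conclude that $\iota_C$ is surjective. Since $C$ has order $p=\operatorname{char}k$, its source has dimension $|Y'/C|=|Y/C|$. Its target has dimension $|Y/C|+(p-1)|Y^g|$, which is larger. This contradiction completes the proof of Theorem A. ∎

## 10. Proof of Theorem B

Let $p$ be arbitrary. In $K^b(\mathcal C^{\rm gr})$, the complexes $F_s=[B_s\to\mathbf 1(1)]$ are invertible and satisfy the braid relations [ARV]. So $FF_sF^{-1}\cong F_{s'}$, where $s'=w_0sw_0$.

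The object $B_s$ is the cone of a generator of $\operatorname{Hom}(\mathbf 1(1)[-1],F_s)\cong\mathbb Z_p$. Hence $FB_sF^{-1}\cong B_{s'}$, and conjugation by $F$ preserves $\mathcal C^{\rm gr}$. In particular $F\Theta\cong\Theta'F$, where all summands of $\Theta'$ lie in cells $\le_pJ$.

The complex $F$ acts on $K^b(\bar{\mathcal P})$ by an equivalence. So $FB_w$ is indecomposable there for $w\in J$. By (2.1) it is a summand of
$$F\Theta\Theta B_w\cong\Theta'(F\Theta B_w).$$
By Lemma 3.1, all differentials of the complex on the right are split. That complex is therefore homotopy equivalent to one with zero differential. Hence $FB_w$ is isomorphic in $K^b(\bar{\mathcal P})$ to one indecomposable object in one degree.

Minimal complexes remain minimal in $\bar{\mathcal P}$. So the minimal complex of $FB_w$ has exactly one summand in $J$, say $B_{w^\sharp}(x_w)$ in degree $n_w$. It lies in the left $p$-cell of $w$, by Lemma 2.2 applied to $I_{\le J}/I_{<J}$.

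For $u\in J$, a shift of $B_u$ is a summand of $TB_wT$. So a shift of $FB_u$ is a summand of $(FTF^{-1})(FB_w)T$. This complex has summands in $J$ only in degree $n_w$. Thus $n_u=n_w=:n$.

Setting $v=1$ gives $w^{\sharp\sharp}=w$. Applying the bar involution, which inverts $H_{w_0}$, gives $x_{w^\sharp}=x_w$. Hence
$$H_{w_0}^2\,{}^pb_w\equiv v^{2x_w}\,{}^pb_w.$$
The element $H_{w_0}^2$ is central. Its diagonal matrix therefore commutes with that of $h\mapsto\theta h\theta$, taken over $\mathbb Z[v^{\pm1}]$, and all entries of the latter are nonzero. So $x_w$ is constant on $J$. ∎

## References

[AR] P. Achar, S. Riche, *Modular perverse sheaves on flag varieties I: tilting and parity sheaves*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[ARV] P. Achar, S. Riche, C. Vay, *Mixed perverse sheaves on flag varieties for Coxeter groups*, Canad. J. Math. 72 (2020).

[BB] W. Borho, J.-L. Brylinski, *Differential operators on homogeneous spaces III*, Invent. Math. 80 (1985).

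[BFO] R. Bezrukavnikov, M. Finkelberg, V. Ostrik, *On tensor categories attached to cells in affine Weyl groups III*, Israel J. Math. 170 (2009).

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

[BV] D. Barbasch, D. Vogan, *Unipotent representations of complex semisimple groups*, Ann. of Math. 121 (1985).

[EJ] B. Elias, L. T. Jensen, *Categorical diagonalization and p-cells*, with an appendix by J. Gibson, arXiv:2111.12190.

[ENO] P. Etingof, D. Nikshych, V. Ostrik, *Fusion categories and homotopy theory*, Quantum Topol. 1 (2010).

[EO] P. Etingof, V. Ostrik, *Finite tensor categories*, Mosc. Math. J. 4 (2004).

[EW] B. Elias, G. Williamson, *Soergel calculus*, Represent. Theory 20 (2016).

[G] M. Geck, *On the Kazhdan–Lusztig order on cells and families*, Comment. Math. Helv. 87 (2012).

[GP] M. Geck, G. Pfeiffer, *Characters of Finite Coxeter Groups and Iwahori–Hecke Algebras*, Oxford, 2000.

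[J1] L. T. Jensen, *The ABC of p-cells*, arXiv:1901.02323.

[J2] L. T. Jensen, *Cellularity of the p-canonical basis for symmetric groups*, arXiv:2009.11715.

[JW] L. T. Jensen, G. Williamson, *The p-canonical basis for Hecke algebras*, arXiv:1510.01556.

[KM] T. Kildetoft, V. Mazorchuk, *Special modules over positively based algebras*, Doc. Math. 21 (2016).

[KMMZ] T. Kildetoft, M. Mackaay, V. Mazorchuk, J. Zimmermann, *Simple transitive 2-representations of small quotients of Soergel bimodules*, Trans. Amer. Math. Soc. 371 (2019).

[KT] M. Kashiwara, T. Tanisaki, *The characteristic cycles of holonomic systems on a flag manifold*, Invent. Math. 77 (1984).

[L1] G. Lusztig, *Leading coefficients of character values of Hecke algebras*, Proc. Sympos. Pure Math. 47 (1987).

[L2] G. Lusztig, *Hecke Algebras with Unequal Parameters*, CRM Monograph Series 18, 2003.

[LM] M. Lanini, P. McNamara, *Singularities of Schubert varieties within a right cell*, SIGMA 17 (2021).

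[MMMTZ] M. Mackaay, V. Mazorchuk, V. Miemietz, D. Tubbenhauer, X. Zhang, *Simple transitive 2-representations of Soergel bimodules for finite Coxeter types*, Proc. London Math. Soc. 126 (2023), arXiv:1906.11468.

[MRT] V. Miemietz, M. Roth, D. Tubbenhauer, *The subregular and submaximal p-cells*, arXiv:2608.19798.

[R] A. Robert, *A Course in p-adic Analysis*, Springer, 2000.

[T] T. Tanisaki, *Characteristic varieties of highest weight modules and primitive quotients*, Adv. Stud. Pure Math. 14 (1988).

[VW] K. Vilonen, G. Williamson, *Characteristic cycles and decomposition numbers*, Math. Res. Lett. 20 (2013).

[W] G. Williamson, *Schubert calculus and torsion explosion*, J. Amer. Math. Soc. 30 (2017).
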